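\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Tschirnhaus transformations over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

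\begin{abstract}
We show that every extension of degree $n \ge 81$ of a number field $k$
is defined by a polynomial whose first $\lfloor n^{1/4} \rfloor$
coefficients come from a finite list depending only on $k$ and $n$.
Thus $n - \lfloor n^{1/4} \rfloor$ parameters describe all such extensions,
although the essential dimension of $\Sym_n$ is expected to be $n-3$.
A similar bound holds for the imprimitive pseudo-reflection groups.
The main ingredient is a Hasse principle for systems of trace equations,
in which the number of variables is polynomial in the degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero. An \'etale $k$-algebra $E$ of
degree $n$ can be written as $k[T]/(f)$, where
\begin{equation} \label{e.poly}
f(T) = T^n + a_1 T^{n-1} + \dots + a_n
\end{equation}
is the characteristic polynomial of a generator of $E$. A change of
generator is called a \emph{Tschirnhaus transformation}. It is a classical
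problem to use such transformations to reduce the number of parameters
in~\eqref{e.poly}.

If the reduction is required to work over every field containing $k$, the
least number of parameters is the essential dimension $\ed_k(\Sym_n)$ of
J.~Buhler and Z.~Reichstein~\cite{bur}. One has $\ed_k(\Sym_n) \le n-3$ for
$n \ge 5$, and equality is widely expected; see~\cite{er}, where it is shown
to fail in odd characteristic. For every other irreducible
pseudo-reflection group, the essential dimension was determined by A.~Duncan
and Z.~Reichstein~\cite[Theorem 1.3]{dr}. It always differs from the rank
by at most $2$.

This paper concerns the same problem for equations over a given number field
$k$. The \emph{parametric dimension} $\pd_k(G)$ of a finite group $G$ is the
least dimension of a $k$-variety $Z$, possibly reducible, which carries a
$G$-torsor having every $G$-torsor over $k$ among its fibres. This invariant
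was introduced, in the language of function fields, by J.~K\"onig and
D.~Neftin~\cite{kn}; see also~\cite{dkln}. They observed that the inequality
$\pd_k(G) \le \ed_k(G)$ can be strict. They also proved that two parameters
suffice over almost all completions of $k$, while expecting $\pd_k(G)$ to be
unbounded as $G$ varies. We know of no earlier bound for $\pd_k(\Sym_n)$
below $n-3$. Our main result saves a power of $n$.

\begin{thm} \label{thm.sym}
Let $k$ be a number field, $n \ge 81$ and $m = \lfloor n^{1/4} \rfloor$.

\smallskip
(a) There is a finite set $B \subset k^m$ such that every \'etale $k$-algebra
of degree $n$ is isomorphic to $k[T]/(f)$ for some $f$ as in~\eqref{e.poly}
with $(a_1, \dots, a_m) \in B$.

\smallskip
(b) $\pd_k(\Sym_n) \le n - \lfloor n^{1/4} \rfloor$.
\end{thm}

In particular, the arithmetic analogue of the formula $\ed(\Sym_n) = n-3$ is
false for every number field and every $n \ge 256$. Passing a polynomial
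curve through $B$, one obtains a single polynomial with $n-m+1$ parameters
which specializes to every extension of $k$ of degree $n$.

The same phenomenon occurs for the imprimitive pseudo-reflection groups
$G(d,l,n) \subset \GL_n$. Here $l$ divides $d$, and $G(d,l,n)$ has index $l$
in the monomial group $G(d,1,n) = \mu_d^n \rtimes \Sym_n$. For $d \ge 2$ and
$n \ge 5$ its essential dimension is $n$ or $n-1$, by~\cite{dr}.

\begin{thm} \label{thm.refl}
Let $k$ be a number field containing a primitive $d$th root of unity.
If $m \ge 3$ and $n \ge 2d^3m^4$, then $\pd_k(G(d,l,n)) \le n-m$.
\end{thm}

Both theorems rest on the following local-global principle.

\begin{thm} \label{thm.hasse}
Let $J$ be a finite set of positive integers, with largest element $t \ge 2$
and sum $w$. Let $E$ be an \'etale algebra of degree
\[ n > 2t(t-1)w \]
over a number field $k$. Choose $c_j \in E^*$ and $b_j \in k$ for $j \in J$,
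and let $X$ be the $k$-variety of non-singular solutions $x$ of the system
\begin{equation} \label{e.system}
\Tr_{E/k}(c_j x^j) = b_j \qquad (j \in J).
\end{equation}
If $X(k_v) \ne \emptyset$ for every place $v$ of $k$, then $X(k)$ is dense in
$\prod_v X(k_v)$.
\end{thm}

Here we regard $E$ as an $n$-dimensional affine space over $k$, and call a
solution \emph{non-singular} if the Jacobian matrix has rank $|J|$ there.

Hermite and Joubert showed that one can arrange $a_1 = a_3 = 0$ in degrees $5$
and $6$; see~\cite{coray}. Theorem~\ref{thm.hasse} yields the following
counterpart in large degree.

\begin{cor} \label{cor.hermite}
Let $m \ge 3$ be odd, and let $E/k$ be a tamely ramified extension of number
fields of degree $n \ge 10m^4$. Then $E \simeq k[T]/(f)$ for some $f$ as
in~\eqref{e.poly} with $a_1 = a_3 = \dots = a_m = 0$.
\end{cor}

The general theorems on forms in many variables, due to
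B.~J.~Birch~\cite{birch}, T.~D.~Browning and D.~R.~Heath-Brown~\cite{bhb}, and
C.~Frei and M.~Madritsch~\cite{fm}, require $n$ to be exponential in $t$. They
could save only about $\log n$ parameters. Polynomial bounds are classical
for diagonal systems, that is, for $E = k^n$, where the exponential sum
attached to~\eqref{e.system} is a product of $n$ factors. When $E$ is a field
there is no such factorization.

We treat this sum as a Weyl sum in \emph{one} variable over $E$. Vinogradov's
mean value theorem for number fields, proved by T.~D.~Wooley~\cite{wooley},
shows that the sum is small unless its coefficients are close to elements of
$E$. The coefficients are defined over the completions of $k$, and the product
formula then forces the approximating elements to lie in $k$. The saving in
the exponent is proportional to $[E:k]$, while the saving we need does not
depend on $E$. The passage from a mean value to a pointwise bound follows
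Vinogradov's method, as in~\cite[Chapter 5]{vaughan} and~\cite{baker}. For the
adelic form of the circle method, see~\cite{igusa}. Theorem~\ref{thm.hasse} is
proved in Sections~\ref{sect.prelim}--\ref{sect.hasse}, and the local problems
are treated in Sections~\ref{sect.main} and~\ref{sect.hermite}.

Our results do not decide whether $\ed_k(\Sym_n) = n-3$. Indeed, the normal
forms of Theorem~\ref{thm.sym} fail over suitable larger fields when $n$ is
large; see Example~\ref{ex.versal}. Nor do we expect the exponent $1/4$ to be
optimal. A smooth complete intersection of degrees $1, \dots, m$ in $\bbP^n$
is Fano when $m(m+1)/2 \le n$, which suggests the exponent $1/2$. If accessory
irrationalities are allowed, a saving of $\sqrt{n}$ has been obtained by
Z.~Reichstein and F.~Scavia~\cite{rs}. No extension of $k$ is made here.

\section{Proof of Theorem~\ref{thm.hasse}: preliminaries}
\label{sect.prelim}

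Let $L$ be a number field of degree $N$, with ring of integers $\calO$ and
ring of ad\`eles $\Ad_L$. Put $L_\infty = L \otimes \bbR$. For a place $v$ of
$L$ above $p \le \infty$, let $\| \cdot \|_v$ be the absolute value extending
the usual one on $\bbQ_p$, and set $n_v = [L_v : \bbQ_p]/N$. Thus
$\sum_{v \mid \infty} n_v = 1$, and $\prod_v \|x\|_v^{n_v} = 1$ for
$x \in L^*$. We will use the following standard count;
see~\cite[Chapter V, \S 1]{lang}.

\begin{lem} \label{lem.box}
Let $r_v$ be positive real numbers, almost all equal to $1$. The number of
$x \in L$ with $\|x\|_v \le r_v$ for every $v$ is
$O(1 + \prod_v r_v^{N n_v})$, where the implied constant depends only on $L$.
\end{lem}

Let $J$ be any finite set of positive integers. For
$\beta = (\beta_j) \in \Ad_L^J$, define
\[ h_v(\beta) = \max \bigl( 1, \max_j \|\beta_j\|_v \bigr)
\quad \text{and} \quad H(\beta) = \prod_v h_v(\beta)^{n_v}. \]
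For a real number $P \ge 1$, let $\delta_P \beta$ be obtained from $\beta$ by
multiplying the archimedean components of each $\beta_j$ by $P^j$. The finite
components are left unchanged. A single ad\`ele is treated as having index
$j = 1$. Set
\[ H_P(\beta) = H(\delta_P \beta). \]
The function $H_P$ is unchanged by extension of $L$ and by automorphisms of
$L$. It does not increase when a coordinate is deleted, and it changes by a
bounded factor when the coordinates are multiplied by fixed elements of $L^*$.
Moreover,
\begin{equation} \label{e.triangle}
H_P(\alpha \pm \beta) \le 2 H_P(\alpha) H_P(\beta).
\end{equation}

\begin{lem} \label{lem.liouville}
(a) If $0 \ne \gamma \in L^J$, then $H_P(\gamma) \ge P$.

\smallskip
(b) Let $k$ be a subfield of $L$. If $\alpha \in \Ad_k^J$ and $\gamma \in L^J$
satisfy $2H_P(\alpha - \gamma)^2 < P$, then $\gamma \in k^J$.
\end{lem}

\begin{proof}
(a) Choose $j$ with $\gamma_j \ne 0$. Then
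$H_P(\gamma) \ge P^j \prod_v \|\gamma_j\|_v^{n_v} = P^j$.

(b) We may assume that $L/k$ is Galois. Each $\tau \in \Gal(L/k)$ fixes
$\alpha$, so $H_P(\alpha - \tau\gamma) = H_P(\alpha - \gamma)$.
By~\eqref{e.triangle}, $H_P(\gamma - \tau\gamma) < P$. Hence
$\gamma = \tau\gamma$ by (a).
\end{proof}

\section{A variant of Weyl's inequality}

We keep the notation of the previous section and fix an integer $t \ge 2$.
Write $e(z) = \exp(2\pi i z)$. Let $\psi_L$ be the character of $\Ad_L/L$
which equals $e(\Tr_{L/\bbQ} \, x)$ on $L_\infty$ and is trivial on the
integral finite ad\`eles. Normalize the Haar measure so that $\Ad_L/L$ has
volume $1$.

A \emph{test function} on $\Ad_L$ is a product $\Phi = \Phi_\infty \Phi_f$,
where $\Phi_\infty$ is a smooth function on $L_\infty$, $\Phi_f$ is a locally
constant function on the finite ad\`eles, and both have compact support. Fix
such a $\Phi$. For $a = (a_1, \dots, a_t) \in \Ad_L^t$, set
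$g_a(x) = a_1 x + \dots + a_t x^t$ and
\[ S_P(a) = P^{-N} \sum_{x \in L} \Phi(\delta_P^{-1} x) \, \psi_L(g_a(x)),
\qquad I(a) = \int_{\Ad_L} \Phi(x) \, \psi_L(g_a(x)) \, dx. \]
Both functions are bounded, and $S_P(a)$ depends only on $a$ modulo $L^t$.

We write $a' = (a_2, \dots, a_t)$, retaining the indices $2, \dots, t$, and
$\mathbf{e} = (1, 0, \dots, 0)$. Throughout this section $P$ is sufficiently
large. Implied constants may depend on $L$, $t$, $\Phi$ and the exponents that
appear, but not on $P$ or on the arguments of $S_P$ and $I$. Our goal is the
following proposition.

\begin{prop} \label{prop.weyl}
Suppose $\sigma > 0$ and $t(t-1)\sigma < \eta < 1/2$.

\smallskip
(a) If $|S_P(a)| \ge P^{-N\sigma}$, then $H_P(a - \gamma) \le P^{\eta}$ for
some $\gamma \in L^t$.

\smallskip
(b) Fix $\eta' < 1/2$ and $A > 0$. If $H_P(\beta) \le P^{\eta'}$, then
$S_P(\beta) = I(\delta_P \beta) + O(P^{-A})$.

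\smallskip
(c) $I(\beta) \ll H(\beta)^{-2N\sigma}$ for every $\beta \in \Ad_L^t$.
\end{prop}

Let $\calO(R)$ denote the set of $x \in \calO$ with $\|x\|_v \le R$ for all
$v \mid \infty$. We need Vinogradov's mean value theorem at the critical
exponent.

\begin{thm}[{Wooley \cite[Section 15]{wooley}}] \label{thm.wooley}
Let $s = t(t-1)/2$ and $\varepsilon > 0$. For $R \ge 1$, the system
\[ x_1^j + \dots + x_s^j = y_1^j + \dots + y_s^j \qquad (1 \le j \le t-1) \]
has $O(R^{Ns + \varepsilon})$ solutions with $x_i, y_i \in \calO(R)$.
\end{thm}

We first approximate the non-linear coefficients.

\begin{lem} \label{lem.nonlinear}
Suppose $0 < t(t-1)\sigma < 1$ and $\varepsilon > 0$. If
$|S_P(a)| \ge P^{-N\sigma}$, then there is
$\gamma' = (\gamma_2, \dots, \gamma_t) \in L^{t-1}$ such that
\[ H_P(a' - \gamma') \ll P^{t(t-1)\sigma + \varepsilon}. \]
\end{lem}

\begin{proof}
We may take $\varepsilon$ small. After multiplying the variable $x$ by a fixed
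integer, we may assume that $\Phi_f$ is supported on the integral ad\`eles.
This changes heights by a bounded factor. After subtracting an element of
$L^t$, we may also assume that the finite components of $a$ are integral. Then
\[ P^N S_P(a) = \sum_{x \in \calO} W(x) \, e(\Tr g_a(x)),
\qquad W(x) = \Phi(\delta_P^{-1} x), \]
where only the archimedean components of $a$ occur.

On $\calO$, the function $\Phi_f$ is a finite linear combination of additive
characters. Together with Fourier inversion for $\Phi_\infty$, this gives a
complex measure $\mu$ on $L_\infty$, of total variation $O(1)$, such that
$W(x) = \int e(\Tr \lambda x) \, d\mu(\lambda)$ for $x \in \calO$.

\smallskip
\emph{Step 1: Shifting the variable.}
Let $\mathfrak{d}$ be the different of $L$. On the torus
$\bbT = (L_\infty/\mathfrak{d}^{-1})^{t-1}$, consider
\[ f(\theta) = \sum_{x \in \calO(CP)}
e\bigl( \Tr( \theta_1 x + \dots + \theta_{t-1} x^{t-1} + a_t x^t ) \bigr), \]
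where $C$ is a large constant. Write
$g_a(x+y) = \sum_{j=0}^t \theta_j(y) x^j$ and set
$\theta(y) = (\theta_1(y), \dots, \theta_{t-1}(y))$. For $y \in \calO(P)$,
replacing $x$ by $x+y$ gives
\[ P^N |S_P(a)| \le \int |f(\theta(y) + \lambda \mathbf{e})| \, d|\mu|(\lambda). \]
Put $s = t(t-1)/2$. By H\"older's inequality,
\begin{equation} \label{e.large}
P^{2sN(1-\sigma)} \ll \int |f(\theta(y) + \lambda \mathbf{e})|^{2s} \,
d|\mu|(\lambda) \qquad (y \in \calO(P)).
\end{equation}

Use a $\bbZ$-basis of $\mathfrak{d}^{-1}$ to identify each factor of $\bbT$
with $(\bbR/\bbZ)^N$. Cut $\bbT$ into congruent rectangular cells whose sides
in the $j$th factor are comparable to $P^{-j}$. The frequencies of $f^s$ in
the $j$th factor are $O(P^j)$, and $1 + \dots + (t-1) = s$. Hence, if
$\Theta \subset \bbT$ has at most one point in each cell, the large sieve
inequality \cite[Lemma 5.3]{vaughan} and Theorem~\ref{thm.wooley} give
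\[ \sum_{\theta \in \Theta} |f(\theta + \lambda \mathbf{e})|^{2s}
\ll P^{Ns} \int_{\bbT} |f|^{2s} \ll P^{2Ns + \varepsilon}, \]
uniformly in $\lambda$. (To apply the large sieve, split $\Theta$ into $O(1)$
subsets with no two points in adjacent cells.)

Comparing this with~\eqref{e.large}, we see that the points $\theta(y)$, for
$y \in \calO(P)$, occupy $O(P^{2sN\sigma + \varepsilon})$ cells. Let
$0 < \kappa \le 1$ be a small constant, to be chosen below. By the pigeonhole
principle there is a set $Y \subset \calO(\kappa P)$ with
\begin{equation} \label{e.many}
|Y| \gg_\kappa P^{N(1 - 2s\sigma) - \varepsilon}
\end{equation}
such that the points $\theta(y)$, $y \in Y$, lie in a single cell.

\smallskip
\emph{Step 2: Solving for the coefficients.}
Fix $y_0 \in Y$. For $y \in Y$ and $2 \le j \le t$, the binomial theorem gives
\[ \theta_{j-1}(y) - \theta_{j-1}(y_0)
= j (y - y_0) a_j + \sum_{i > j} u_{ij} (y - y_0) a_i, \]
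where $u_{ij} \in \calO$ has size $O(P^{i-j})$. The left side lies in
$\mathfrak{d}^{-1} + O(P^{1-j})$. Multiplying by $t!/j!$ and using descending
induction on $j$, we obtain
\[ \frac{t!}{(j-1)!} \, (y - y_0) \, a_j \in \mathfrak{d}^{-1} + O(P^{1-j}). \]
Let $q$ be $t!$ times the norm of $\mathfrak{d}$, and put $Z = q(Y - y_0)$.
For each $z \in Z$ there are elements $p_j(z) \in \calO$ such that
\begin{equation} \label{e.approx}
\| z a_j - p_j(z) \|_v \ll P^{1-j} \qquad (v \mid \infty, \; 2 \le j \le t).
\end{equation}
The implied constant does not depend on $\kappa$.

For $z, \tilde z \in Z$, every conjugate of the algebraic integer
$\tilde z p_j(z) - z p_j(\tilde z)$ is $O(\kappa P^{2-j})$. We choose $\kappa$
so small that this forces it to vanish. Since $|Z| > 1$, there are then
$\gamma_j \in L$ with $p_j(z) = \gamma_j z$ for every $z \in Z$.

\smallskip
\emph{Step 3: Bounding the height.}
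Put $h_v = h_v(\delta_P(a' - \gamma'))$ and let $z \in Z$. At a finite place,
$z$ and all the $z(a_j - \gamma_j)$ are integral, so $\|z\|_v \le 1/h_v$. At
an archimedean place, \eqref{e.approx} and the bound $\|z\|_v \ll P$ give
$\|z\|_v \ll P/h_v$. By Lemma~\ref{lem.box},
\[ |Y| = |Z| \ll 1 + \bigl( P/H_P(a' - \gamma') \bigr)^N. \]
The right side of~\eqref{e.many} tends to infinity with $P$, so the lemma
follows.
\end{proof}

The linear coefficient is handled by Poisson summation, which gives
\begin{equation} \label{e.poisson}
S_P(\beta) = \sum_{\xi \in L} I\bigl( \delta_P(\beta + \xi \mathbf{e}) \bigr).
\end{equation}

\begin{lem} \label{lem.linear}
Let $\varepsilon, A > 0$, and suppose $H_P(\beta') \le P$. The sum of the
absolute values of those terms in~\eqref{e.poisson} for which
$H_P(\beta + \xi \mathbf{e}) > P^{\varepsilon} H_P(\beta')$ is $O(P^{-A})$.
\end{lem}

\begin{proof}
Put $b = \delta_P(\beta + \xi \mathbf{e})$ and $h_v = h_v(b')$. Note that
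$h_v$ does not depend on $\xi$.

Let $v$ be finite. Translation by an element $y \in L_v$ with
$\|y\|_v \le c_v/h_v$ preserves $\Phi$, and preserves
$\psi_L(b_2x^2 + \dots + b_t x^t)$ on the support of $\Phi$. Here $c_v > 0$ is
a constant, equal to $1$ for almost all $v$. Thus $I(b) = \psi_L(b_1 y) I(b)$
for all such $y$. It follows that $I(b) = 0$ unless
\begin{equation} \label{e.finite}
\|\beta_1 + \xi\|_v \le C_v h_v \quad \text{for every finite $v$},
\end{equation}
for certain constants $C_v \ge 1$, almost all equal to $1$. From now on we
consider only those $\xi$ which satisfy~\eqref{e.finite}.

Set $R(\xi) = \max(1, \max_{v \mid \infty} \|b_1\|_v/h_v)$. Suppose $R(\xi)$
exceeds a suitable constant, and let $v$ be a place where the maximum is
attained. In some direction of $L_v$, the derivative of the phase
$\Tr g_b(x)$ has size $\gg \|b_1\|_v$ throughout the support of $\Phi_\infty$,
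while its higher derivatives in this direction are $O(h_v)$. Repeated
integration by parts gives $I(b) \ll R(\xi)^{-A'}$ for every $A' > 0$. This
bound is trivial when $R(\xi)$ is bounded.

Apply Lemma~\ref{lem.box} to differences of elements with $R(\xi) \le R$. It
shows that the number of such elements is
\[ \ll 1 + \bigl( R H_P(\beta')/P \bigr)^N \ll R^N. \]
Finally, \eqref{e.finite} implies $H(b) \ll R(\xi) H_P(\beta')$. So the terms
in the statement have $R(\xi) \gg P^{\varepsilon}$. We conclude by summing
over dyadic ranges of $R(\xi)$, with $A'$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.weyl}]
(a) By Lemma~\ref{lem.nonlinear}, there is $\gamma' \in L^{t-1}$ with
$H_P(a' - \gamma') \le P^{\eta - \varepsilon}$, where $\varepsilon > 0$ is
fixed and small. Let $\beta = a - (0, \gamma')$. Since
$|S_P(\beta)| \ge P^{-N\sigma}$, Lemma~\ref{lem.linear} shows that
$H_P(\beta + \xi \mathbf{e}) \le P^{\eta}$ for some $\xi \in L$. Take
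$\gamma = (-\xi, \gamma')$.

(b) For $\xi \ne 0$, Lemma~\ref{lem.liouville}(a) and~\eqref{e.triangle} give
$H_P(\beta + \xi \mathbf{e}) \ge P^{1 - \eta'}/2$. Now apply
Lemma~\ref{lem.linear} with $0 < \varepsilon < 1 - 2\eta'$.

(c) We may assume that $H(\beta)$ is large. Fix $\eta' \in (\eta, 1/2)$,
define $P$ by $H(\beta) = P^{\eta'}$, and put $a = \delta_P^{-1}\beta$.
Suppose $\gamma \in L^t$ satisfies $H_P(a - \gamma) \le P^{\eta}$. Then
$H_P(\gamma) \le 2P^{\eta + \eta'} < P$, so $\gamma = 0$. This contradicts
$H_P(a) = P^{\eta'}$. Hence $|S_P(a)| < P^{-N\sigma}$ by (a), and (b) yields
$I(\beta) \ll P^{-N\sigma} \le H(\beta)^{-2N\sigma}$.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm.hasse}}
\label{sect.hasse}

Put $D = [k : \bbQ]$, $r = |J|$ and $F(x) = (\Tr_{E/k}(c_j x^j))_{j \in J}$.
The hypothesis on $n$ allows us to choose $\sigma$, $\eta$ and $\eta_1$ with
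\begin{equation} \label{e.sigma}
n\sigma > w \quad \text{and} \quad t(t-1)\sigma < \eta < \eta_1 < 1/2.
\end{equation}
Write $E$ as a product of fields $L_i$, and let $\Phi$ be a product of test
functions on the $\Ad_{L_i}$. For $\alpha \in \Ad_k^J$, define
\begin{align*}
S_P^E(\alpha) &= P^{-Dn} \sum_{x \in E} \Phi(\delta_P^{-1}x) \,
\psi_k(\alpha \cdot F(x)), \\
I^E(\alpha) &= \int_{E \otimes \Ad_k} \Phi(x) \, \psi_k(\alpha \cdot F(x)) \, dx.
\end{align*}
Since $\psi_{L_i} = \psi_k \circ \Tr_{L_i/k}$, these are the products over $i$
of the sums and integrals of the previous section. The $i$th factor is
evaluated at the vector whose $j$th coordinate is $c_{ij}\alpha_j$ for
$j \in J$ and $0$ for $j \notin J$. Here $c_{ij} \in L_i^*$ is the $i$th
component of $c_j$.

Let $| \cdot |_v = \| \cdot \|_v^{Dn_v}$ be the normalized absolute value on
$k_v$, extended to vectors by taking the maximum.
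Proposition~\ref{prop.weyl}(c) and~\eqref{e.sigma} give
\begin{equation} \label{e.decay}
I^E(\beta) \ll H(\beta)^{-2Dw} = \prod_v \max(1, |\beta|_v)^{-2w}.
\end{equation}
Note that $2w \ge r+2$. At a finite place with residue field of order $q_v$,
the region $|\beta|_v > 1$ contributes
$O(\sum_{l \ge 1} q_v^{l(r-2w)}) = O(q_v^{-2})$ to the integral of the $v$th
factor. The archimedean factors are integrable too. Thus $I^E$ is integrable,
and
\[ \rho(u) = \int_{\Ad_k^J} I^E(\beta) \, \psi_k(-\beta \cdot u) \, d\beta \]
is a continuous function on $\Ad_k^J$.

\begin{prop} \label{prop.count}
As $P \to \infty$, uniformly in $u \in k^J$,
\[ \sum_{x \in E, \; F(x) = u} \Phi(\delta_P^{-1}x)
= P^{D(n-w)} \bigl( \rho(\delta_P^{-1}u) + o(1) \bigr). \]
\end{prop}

\begin{proof}
By orthogonality, the left side equals
\begin{equation} \label{e.circle}
P^{Dn} \int_{\Ad_k^J/k^J} S_P^E(\alpha) \, \psi_k(-\alpha \cdot u) \, d\alpha.
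\end{equation}
Let $\mathfrak{M} = \{ \beta \in \Ad_k^J : H_P(\beta) \le P^{\eta_1} \}$.
By~\eqref{e.triangle} and Lemma~\ref{lem.liouville}(a), $\mathfrak{M}$ maps
injectively to $\Ad_k^J/k^J$ when $P$ is large.

Suppose that the $i$th factor of $S_P^E(\alpha)$ has absolute value at least
$P^{-[L_i : \bbQ]\sigma}$. Apply Proposition~\ref{prop.weyl}(a), discard the
coordinates outside $J$, and divide the remaining ones by $c_{ij}$. This
produces $\gamma \in L_i^J$ with $H_P(\alpha - \gamma) \ll P^{\eta}$. By
Lemma~\ref{lem.liouville}(b), $\gamma$ lies in $k^J$. Therefore
$\alpha \in k^J + \mathfrak{M}$.

Outside $k^J + \mathfrak{M}$ we consequently have
$|S_P^E(\alpha)| \le P^{-Dn\sigma}$, which is $o(P^{-Dw})$ by~\eqref{e.sigma}.
On $\mathfrak{M}$, Proposition~\ref{prop.weyl}(b), with
$\eta' \in (\eta_1, 1/2)$, gives
$S_P^E(\beta) = I^E(\delta_P\beta) + O(P^{-A})$ for every $A$. The map
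$\delta_P$ multiplies the measure on $\Ad_k^J$ by $P^{Dw}$.
Hence~\eqref{e.circle} equals
\[ P^{D(n-w)} \left( \int_{H(\beta) \le P^{\eta_1}} I^E(\beta) \,
\psi_k(-\beta \cdot \delta_P^{-1}u) \, d\beta + o(1) \right). \]
Since $I^E$ is integrable, the proposition follows.
\end{proof}

We now choose $\Phi$ so that $\rho(b) > 0$, where $b = (b_j)$. Take
$\Phi = \prod_v \Phi_v$, with $\Phi_v$ non-negative and non-zero on
$E_v = E \otimes k_v$. Give $k_v$ its self-dual measure, and give the maximal
order of $E_v$ volume $1$ for almost all $v$. Then $I^E = \prod_v I_v$ and
$\rho = \prod_v \rho_v$. By Fourier inversion, $\rho_v$ is the continuous
density of the measure $F_*(\Phi_v \, dx)$ on $k_v^J$.

First let $\Phi_v$ be the characteristic function of the maximal order at
every finite $v$. Applying~\eqref{e.decay} to ad\`eles supported at one place,
we see that $I_v(\beta) \ll \max(1, |\beta|_v)^{-2w}$, uniformly in $v$. For
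almost all $v$, the vector $b$ is integral and $I_v(\beta) = 1$ for
$|\beta|_v \le 1$. Hence $\rho_v(b) = 1 + O(q_v^{-2})$. It follows that
$\prod_{v \notin S} \rho_v(b) > 0$ for every sufficiently large finite set of
places $S$.

Fix such a set $S$, containing the archimedean places. For $v \in S$, let
$x_v \in X(k_v)$ be given, together with an open neighbourhood
$U_v \subset E_v$ on which $F$ is a submersion. Replace $\Phi_v$ by a
non-negative function of the required product form, supported in $U_v$ and
positive at $x_v$. By the implicit function theorem, $F_*(\Phi_v \, dx)$
dominates a positive multiple of Haar measure near $b$. Thus $\rho_v(b) > 0$
for $v \in S$, and so $\rho(b) > 0$.

Finally, take $P = M! + 1$ with $M \to \infty$, and $u = (P^j b_j)_{j \in J}$.
Since $P \to 1$ in $\widehat{\bbZ}$, we have $\delta_P^{-1}u \to b$ in
$\Ad_k^J$. For large $M$, Proposition~\ref{prop.count} therefore provides
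$x \in E$ with $F(x) = u$ and $\Phi(\delta_P^{-1}x) \ne 0$. The element
$x/P \in E$ satisfies $F(x/P) = b$. It lies in $U_v$ for archimedean $v$. The
same holds for finite $v \in S$ when $M$ is large, because $x$ lies in the
compact support of $\Phi_v$ and $P \to 1$ in $k_v$. This proves
Theorem~\ref{thm.hasse}. \qed

\section{Proof of Theorems~\ref{thm.sym} and~\ref{thm.refl}}
\label{sect.main}

Throughout this section we assume that
\begin{equation} \label{e.range}
d \ge 1, \qquad m \ge 3, \qquad n > d^2m^2(dm-1)(m+1).
\end{equation}
Given an \'etale algebra $E$ of degree $n$ and an element $c \in E^*$, we
consider the system
\begin{equation} \label{e.moments}
\Tr\bigl( (cy^d)^j \bigr) = b_j \qquad (1 \le j \le m).
\end{equation}
The inequality for $n$ in~\eqref{e.range} is the hypothesis of
Theorem~\ref{thm.hasse} for $J = \{d, 2d, \dots, md\}$.

By the \emph{conjugates} of an element of $E$ we mean the roots of its
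characteristic polynomial. The Vandermonde determinant shows that a solution
$y$ of~\eqref{e.moments} is non-singular whenever $cy^d$ has at least $m$
distinct non-zero conjugates.

\begin{lem} \label{lem.local}
Let $K$ be a finite extension of $\bbQ_p$, where $p$ is sufficiently large in
terms of $n$. Then for every \'etale $K$-algebra $E$ of degree $n$, every
$c \in E^*$ and every $b \in K^m$, the system~\eqref{e.moments} has a
non-singular solution in $E$.
\end{lem}

\begin{proof}
It suffices to treat $b = 0$. The implicit function theorem then covers all
small $b$, and scaling $y$ by elements of $K^*$ covers the rest.

Assume $p > n$, and let $\varpi$ be a uniformizer of $K$. Each field factor
$L$ of $E$ is tamely ramified. So $L = L_0(\pi)$, where $L_0/K$ is unramified,
$e = [L : L_0]$, and $\pi^e/\varpi$ is a unit of $L_0$. We are free to
multiply $c$ by a $d$th power. As principal units are $d$th powers, we may
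assume that the component of $c$ in $L$ is $\pi^a \omega$, where
$1 \le a \le d$ and $\omega$ is a unit of $L_0$. Set $g = e/\gcd(a,e)$. Then
\begin{equation} \label{e.vanish}
\Tr_{L/K}\bigl( (cy^d)^j \bigr) = 0 \qquad
\text{if $y \in L_0$ and $g \nmid j$.}
\end{equation}

If $g > m$ for some factor, take $y = 1$ in that factor and $y = 0$ in the
others. Then $cy^d$ has at least $g$ distinct non-zero conjugates, and we are
done.

Otherwise $e \le dm$ for every factor, so at most $d^2m$ pairs $(a,e)$ occur.
For one of these pairs, the product $E_0$ of the corresponding fields $L_0$
has degree
\[ \nu \ge \frac{n}{d^3m^2} > m^2 - 1 > 2m. \]
We look for an integral $y \in E_0$, taking $y = 0$ in the other factors. On
the chosen factors, $c^g = \varpi^{ag/e} \kappa$ for a unit $\kappa$ of $E_0$.
Put $h = \lfloor m/g \rfloor$. In view of~\eqref{e.vanish}, the equations
which remain are
\begin{equation} \label{e.residue}
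\Tr_{E_0/K}\bigl( (\kappa y^{dg})^l \bigr) = 0 \qquad (1 \le l \le h).
\end{equation}

Let $R$ be the residue algebra of $E_0$. It is \'etale of degree $\nu$ over
the residue field $\bbF_q$ of $K$. We count the solutions of~\eqref{e.residue}
in $R$ using additive characters. Each non-trivial character of $\bbF_q^h$
gives a product, over the field factors of $R$, of character sums of
non-constant polynomials of degree at most $dm < p$. By Weil's
bound~\cite{weil}, such a sum over a field with $Q$ elements has absolute
value at most $dm\sqrt{Q}$. The number of solutions is therefore
\[ q^{\nu - h} + O_n(q^{\nu/2}). \]

If $z \in R$ has fewer than $m$ distinct non-zero conjugates, it is a root of
$T \cdot Q(T)$ for some monic $Q \in \bbF_q[T]$ of degree $m-1$. Hence only
$O_n(q^{m-1})$ elements $y \in R$ give a value $z = \kappa y^{dg}$ of this
kind. Since $\nu > 2m$ and $h \le m$, the exponent $\nu - h$ exceeds both
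$\nu/2$ and $m-1$. So for large $q$ there is a solution in $R$ for which $z$
has at least $m$ distinct non-zero conjugates.

This solution is non-singular, and it lifts to $E_0$ by Hensel's lemma. For
the lift, $(cy^d)^g$ has at least $m$ distinct non-zero conjugates, and hence
so does $cy^d$.
\end{proof}

\begin{prop} \label{prop.normal}
Let $k$ be a number field and assume~\eqref{e.range}. There is a finite set
$B \subset k^m$ with the following property. For every \'etale $k$-algebra $E$
of degree $n$ and every $c \in E^*$, there is $y \in E^*$ such that $cy^d$
generates $E$ and its characteristic polynomial~\eqref{e.poly} satisfies
$(a_1, \dots, a_m) \in B$.
\end{prop}

\begin{proof}
By Newton's identities, we may prescribe the first $m$ power sums instead of
the first $m$ coefficients. Let $S$ consist of the archimedean places of $k$
and the finitely many other places to which Lemma~\ref{lem.local} does not
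apply. This set depends only on $k$ and $n$.

For $v \in S$, there are finitely many isomorphism classes of pairs
$(E_v, c_v)$, where $E_v$ is an \'etale $k_v$-algebra of degree $n$ and $c_v$
is a unit of $E_v$, taken modulo $d$th powers. For such a pair, let $U_v$ be
the non-empty open set of $y \in E_v^*$ for which $c_v y^d$ has $n$ distinct
conjugates. The left sides of~\eqref{e.moments} define a submersion
$U_v \to k_v^m$. Its image $\Omega_v$ is open and depends only on the class of
the pair. For each way of choosing one class at every $v \in S$, use weak
approximation to select $b \in k^m$ lying in all the corresponding $\Omega_v$.
This gives a finite list of vectors $b$.

Now let $(E,c)$ be given, and take the vector $b$ selected for its completions
at $S$. The system~\eqref{e.moments} has a solution in $U_v$ for $v \in S$. By
Lemma~\ref{lem.local}, it has a non-singular solution at every other place.
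Theorem~\ref{thm.hasse} provides a solution $y \in E$ which lies in $U_v$ for
all $v \in S$. In particular, $y$ is invertible and $cy^d$ generates $E$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.sym} and~\ref{thm.refl}]
Condition~\eqref{e.range} holds if $m \ge 3$ and $n \ge 2d^3m^4$. For $d = 1$
it holds as soon as $m \ge 3$ and $n \ge m^4$. Theorem~\ref{thm.sym}(a) is the
case $d = 1$, $c = 1$ of Proposition~\ref{prop.normal}.

Let $\Gamma = \mu_d^n \rtimes \Sym_n$ act on affine $n$-space $V$. The
quotient map sends $(x_1, \dots, x_n)$ to the polynomial
$f(T) = \prod_i (T - x_i^d)$. It is a $\Gamma$-torsor over the open set where
$f$ is separable and $f(0) \ne 0$. Let $Z$ be the part of this open set where
$(a_1, \dots, a_m) \in B$, and let $Y \subset V$ be its preimage. Both are
smooth of pure dimension $n-m$.

By Kummer theory and Shapiro's lemma, $\Gamma$-torsors over $k$ are classified
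by pairs $(E,c)$, with $c \in E^*$ taken modulo $d$th powers. The fibre over
$f$ corresponds to $(k[T]/(f), T)$. Proposition~\ref{prop.normal} thus says
that every $\Gamma$-torsor over $k$ is a fibre of $Y \to Z$.

Let $G$ be any subgroup of $\Gamma$. A $G$-torsor over $k$ embeds
$G$-equivariantly in the induced $\Gamma$-torsor, and hence in $Y$. So it is a
fibre of $Y \to Y/G$, and $\pd_k(G) \le n-m$. This proves
Theorems~\ref{thm.sym}(b) and~\ref{thm.refl}.
\end{proof}

\section{Proof of Corollary~\ref{cor.hermite}}
\label{sect.hermite}

Write $m = 2r-1$. By Newton's identities, we need a generator $x$ of $E$ such
that $\Tr(x^j) = 0$ for $j \in J = \{1, 3, \dots, m\}$. The bound on $n$ in
Theorem~\ref{thm.hasse} is satisfied. A solution is non-singular as soon as
the squares of its conjugates take at least $r$ distinct values.

If $v$ is archimedean, $E_v$ contains an element whose conjugates are distinct
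and form a set stable under $z \mapsto -z$. This is a non-singular solution,
and every element of $E$ close to it is a generator. It remains to find a
non-singular solution at each finite place $v$.

Suppose that $E_v$ has $r$ disjoint pairs of field factors, with the two
members of each pair of equal degree. Put $x = (i, -i)$ on the $i$th pair and
$x = 0$ elsewhere. This is a non-singular solution.

If there are no such $r$ pairs, then after removing at most $m-1$ factors the
remaining ones have distinct degrees. Some factor $L$ then has degree at least
$4m^2$, since otherwise $n < 4m^3 + 8m^4 \le 10m^4$. Let $e$ and $f$ be the
ramification index and residue degree of $L/k_v$. It suffices to find
$x \in L$, of degree greater than $m$ over $k_v$, with $\Tr_{L/k_v}(x^j) = 0$
for $1 \le j \le m$.

If $e > m$, tameness allows us to take a uniformizer whose $e$th power lies in
the maximal unramified subfield. If $e \le m$, then $f \ge 4m$. Let $\bbF_q$
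be the residue field of $k_v$. Weil's bound for the characters of
$(1 + T\bbF_q[T])/(T^{m+1})$ shows that at least
\[ q^{f-m} - (m-1)q^{f/2} \]
elements of $\bbF_{q^f}$ have a characteristic polynomial whose first $m$
coefficients vanish; see~\cite{hsu}. This number exceeds $2q^{f/2}$, so one of
these elements lies in no proper subfield. Lift its minimal polynomial to
$k_v$, keeping the first $m$ coefficients zero. The lift defines the
unramified extension of degree $f$, and one of its roots in $L$ is the
required element. \qed

\section{Examples}

Our first example shows that the set $B$ in Theorem~\ref{thm.sym} cannot be
replaced by $\{0\}$ when $m$ is large, even if $k$ is totally imaginary. The
obstruction is of the type found by G.~I.~Arkhipov and
A.~A.~Karatsuba~\cite{ak}. The second shows that the theorem does not extend
to arbitrary fields containing $k$.

\begin{example}
Let $\mathfrak{p}$ be a prime of $k$ above $p$, with ramification index $e$
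and norm $q$. Suppose $E$ splits completely at $\mathfrak{p}$ and has a
non-zero element with $a_1 = \dots = a_m = 0$. Then $n \ge p^{l/e}$, where
$l = \lfloor m/2q \rfloor$.
\end{example}

\begin{proof}
We may assume $l \ge 1$. Scale the conjugates
$x_1, \dots, x_n \in k_{\mathfrak{p}}$ so that they are integral and at least
one is a unit. The polynomial
\[ Q(T) = \sum_{i=l}^{2l-1} \binom{2l-1}{i} T^{(q-1)i} (1 - T^{q-1})^{2l-1-i} \]
has degree at most $m$ and no constant term, so $\sum_i Q(x_i) = 0$. Modulo
$\mathfrak{p}^l$, it takes the value $1$ on units and $0$ on integral
non-units. Hence the number of units among the $x_i$ is a positive integer
lying in $\mathfrak{p}^l$.
\end{proof}

\begin{example} \label{ex.versal}
Suppose $n$ is a sum of $s$ powers of $2$ and $2s+2 \le m \le n$. Then there
are a field $K \supset k$ and an \'etale $K$-algebra $E$ of degree $n$ which
has no generator with $a_1, \dots, a_m \in k$.
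\end{example}

\begin{proof}
Let $K = \bar{k}((z_1)) \cdots ((z_M))$, with $M$ large. Let $E$ be a product
of $s$ fields, of total degree $n$, obtained by adjoining square roots of
pairwise disjoint sets of the $z_i$. The trace form of $E$ is diagonal. It has
$s$ entries equal to $1$, and its other entries are distinct non-constant
square-free monomials in the $z_i$. So its Witt index is
$\lfloor s/2 \rfloor$.

If $x$ were a generator as in the statement, the Gram matrix of
$1, x, \dots, x^{s+1}$ would have entries in $k$. Since $\bar{k} \subset K$,
these $s+2$ vectors would span a space containing a totally isotropic subspace
of dimension $\lfloor s/2 \rfloor + 1$, a contradiction.
\end{proof}

\end{document}
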